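\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\xd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}
\allowdisplaybreaks

\title{\textbf{Real-time $n$-point functions in polynomial time\\ via random clusters}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the time-ordered $n$-point functions of lattice $\phi^4$
theory, in real time and at external energies bounded by a fixed
multiple of the mass gap, can be computed by a classical randomized
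algorithm in polynomial time. This holds at any coupling and in any
dimension. The cost is polynomial jointly in the volume, the inverse
lattice spacing, the inverse gap, the time separations and the inverse
error. In particular, at fixed energy a quantum computer has at most a
polynomial advantage in computing these functions.
\end{abstract}

\section{Introduction}

To predict the outcome of a collision in quantum field theory one needs
the time-ordered $n$-point functions, and one needs them at real times
that lie far apart. How much work this takes is a basic question about
the theory. In perturbation theory it becomes a question about Feynman
graphs. Mestre and Oeckl \cite{MeOe:npoint,MeOe:loop} used the coproduct
of the algebra of field operators to obtain recursions that generate the
graphs with their weights and relate complete, connected and 1-particle
irreducible functions. Borinsky \cite{Bor:trop} has given a polynomial
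time algorithm for sampling the Euclidean graphs of a given order. He
also stressed that the cost of a prediction ought to be polynomial in its
accuracy, as the cost of a measurement is.

The perturbation series diverges, however, and so its partial sums do not
reach arbitrary accuracy at a given coupling. The usual alternative is to
sample the Euclidean path integral on a lattice. This gives the $n$-point
functions at imaginary times. Their continuation to a real time $t$
amplifies errors by a factor which is in general exponential in $t$,
while the direct simulation of the Hamiltonian is exponential in the
number of lattice sites. Jordan, Lee and Preskill \cite{JLP:science,JLP:qic}
therefore proposed a quantum algorithm for scattering in massive $\phi^4$
theory. At strong coupling and at high precision it is exponentially
faster than the classical algorithms that were known.

In this article we prove that a classical computer can calculate the
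real-time $n$-point functions of lattice $\phi^4$ theory in polynomial
time, provided $n$ and the ratio of the external energies to the mass gap
are held fixed (Theorem~\ref{thm:main}). The lattice is an arbitrary
graph, and the couplings are subject to no smallness condition. No cutoff
is imposed on the energies of intermediate states. The only dynamical
hypothesis is the gap itself. As a by-product, all energy levels below a
fixed multiple of the gap are computable in polynomial time.

The physical reason is that a state of bounded energy should contain a
bounded number of particles, so that only polynomially many states
matter. The difficulty is to find these states when neither the vacuum
nor the particles are known. We obtain them from the random cluster
representation of the Euclidean theory. A cluster configuration in the
past defines a partition of the time-zero slice, together with a few
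distinguished clusters that reach far back in time. To these data we
attach a small family of vectors. The central step of the proof shows
that the vectors from polynomially many independent configurations span
all states of low energy, approximately and with small coefficients.
Their inner products are given by ferromagnetic Ising models and can be
estimated efficiently. What remains is to diagonalize a matrix of
polynomial size.

Several earlier ideas enter. Extracting energy levels from matrices of
Euclidean correlators is standard in lattice field theory
\cite{LuWo:gevp}, and the effect of noise on such subspace methods is
analyzed in \cite{ELN:qsd}. Closest in spirit is the Monte Carlo
Hamiltonian of \cite{JKLM:mch,HKLM:basis}, a numerical method that uses
randomly chosen field configurations as basis states. At weak coupling,
the states of bounded energy are spanned by polynomials of bounded degree
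in the field \cite{GJS:particle}. Formulas that approximate scattering
amplitudes by Euclidean correlators, and so avoid the obstruction of
\cite{MaTe:nogo}, are given in \cite{BuHa:spectral,PaTa:hr}. None of
these works gives a polynomial bound on the running time.

As for rigorous algorithms, ground state energies and partition functions
of quantum ferromagnets can be approximated in polynomial time
\cite{Bra:stoq,BrGo:ferro}. In one space dimension the low energy
subspace of a spin chain can be found in quasi-polynomial time, if its
dimension is assumed to be polynomial \cite{ALVV:rrg}. We know of no
earlier polynomial time algorithm for the excited states or the long-time
dynamics of $\phi^4$ theory, or of the quantum Ising model on a general
graph. Our proof relies on the algorithms of Jerrum and Sinclair
\cite{JeSi:ising} and of Randall and Wilson \cite{RaWi:sample}, on the
Ising approximation of Simon and Griffiths \cite{SiGr:ising}, and on a
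correlation inequality of Ding, Song and Sun \cite{DSS:ineq}. The latter
was brought to $\phi^4$ theory in \cite{BaDa:lsi}.

Section~\ref{sec:basics} fixes the setting and states the results on
Ising models that we use. Section~\ref{sec:count} derives from the gap a
bound on the number of states. Section~\ref{sec:clusters} constructs the
random spanning set and gives the algorithm for Ising transfer matrices.
The main theorem is proved in Section~\ref{sec:npoint}.
Section~\ref{sec:ext} treats the spectrum, scattering and quantum Ising
models, and Section~\ref{sec:concl} lists what remains open. The appendix
contains the quantitative passage from fields to spins.

\section{Basic definitions}
\label{sec:basics}

\subsection{Lattice fields and $n$-point functions}

\begin{dfn}
A \emph{lattice $\phi^4$ theory} on a finite set $\Lambda$ is given by
the operator $H_0=-\frac12\Delta+V$ on $L^2(\R^\Lambda)$, where
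\[
 V(\phi)=\sum_x(\lambda_x\phi_x^4+\mu_x\phi_x^2)
 -\sum_{x\neq y}J_{xy}\phi_x\phi_y+\mathrm{const},
\]
with $\lambda_x>0$, $\mu_x\in\R$ and $J_{xy}=J_{yx}\ge0$. Let $\Omega$ be
the normalized ground state, $E_0$ its energy and $H=H_0-E_0$. The theory
has \emph{gap} $m$ if $H$ has no spectrum in $(0,m)$. It has \emph{size}
$L\ge2$ if $|\Lambda|$, $\lambda_x^{\pm1}$, $|\mu_x|$, $J_{xy}$ and
$m^{\pm1}$ are all at most $L$.
\end{dfn}

The usual Hamiltonian on a cubic lattice takes this form after a
rescaling of the field. Its size is polynomial in the volume and the
inverse lattice spacing, mass counterterms included. We choose the
additive constant, of size polynomial in $L$, so that
\begin{equation}
 V\ge1+\tfrac12\sum_x\lambda_x\phi_x^4,\qquad
 |\nabla V|\le L^CV,\qquad 1\le E_0\le L^C .
\label{eq:V}
\end{equation}
The last bound follows by using a Gaussian trial state. Throughout, $C$
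denotes a constant that may change from line to line. It depends at most
on the parameters $n$ and $\kappa$ introduced next.

\begin{dfn}
Fix $\kappa\ge1$. A \emph{test function} is a function
$f(t,x)=\int\hat f(\nu,x)e^{-i\nu t}\,\xd\nu$ on $\R\times\Lambda$ such
that each $\hat f(\cdot,x)$ is supported in $[-\kappa m,\kappa m]$ and
has $C^2$ norm at most $L$.
\end{dfn}

Translating a test function by a time $t_0$ increases its $C^2$ norm by a
factor of order $1+t_0^2$. Thus $L$ also controls the time separations.

Set $\phi(t,x)=e^{itH}\phi_xe^{-itH}$ and
$\phi(f)=\sum_x\int f(t,x)\phi(t,x)\,\xd t$. As in \cite{MeOe:npoint} we
regard the \emph{complete} $n$-point functions as a linear form $\rho$ on
the symmetric algebra of field operators,
\[
 \rho(\phi(f_1)\cdots\phi(f_n))=\sum_{x_1,\dots,x_n}\int\xd^nt\,
 \prod_{j}f_j(t_j,x_j)\,
 \langle\Omega,T\phi(t_1,x_1)\cdots\phi(t_n,x_n)\,\Omega\rangle .
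\]
The \emph{connected} $n$-point functions are given by the convolution
logarithm $\sigma=\log_\star\rho$. Explicitly,
\begin{equation}
 \sigma(\phi(f_1)\cdots\phi(f_n))=\sum_{\{I_1,\dots,I_k\}}
 (-1)^{k-1}(k-1)!\prod_{i=1}^k\rho\Big(\prod_{j\in I_i}\phi(f_j)\Big),
\label{eq:log}
\end{equation}
where the sum runs over the partitions of $\{1,\dots,n\}$.

To \emph{compute} a number means to output, by a classical randomized
algorithm, a value which with probability at least $3/4$ differs from it
by at most a given $\eps\in(0,1)$. Repetition and taking medians reduce
the failure probability exponentially. Real numbers and functions in the
input are given by procedures that evaluate them in time polynomial in
the size and the inverse accuracy. The gap is part of the input and is
promised to be valid.

\subsection{Ferromagnets and random clusters}

A \emph{ferromagnet} is a finite graph with couplings $J_{ij}\ge0$ on its
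edges. It gives a configuration of spins $s_i=\pm1$ the weight
$\prod e^{J_{ij}s_is_j}$. We write $\langle\cdot\rangle$ for the
expectation. We need the following four facts.

\begin{itemize}
\item[(F1)] $\langle s_is_j\rangle$ is increasing in all couplings
(Griffiths' inequality).

\item[(F2)] If an external field $h$ with arbitrary signs is added, then
$0\le\Cov_h(s_i,s_j)\le\langle s_is_j\rangle$, where the right hand side
is taken at zero field. The first inequality is the FKG inequality and
the second is \cite[Corollary~1.3]{DSS:ineq}.

\item[(F3)] Put $p=1-e^{-2J}$. Expanding
$e^{Jss'}=e^J\big((1-p)+p\,\one_{s=s'}\big)$ on each edge, and calling
the edge \emph{open} if the second term is chosen, gives a joint law of
spins and edges \cite{EdSo:fk,Gri:rc}. Its edge marginal is the
\emph{random cluster measure}, with weight
$2^{\#\text{clusters}}\prod_{\text{open}}p\prod_{\text{closed}}(1-p)$.
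The probability that $i$ and $j$ lie in the same cluster is
$\langle s_is_j\rangle$. Conditioning on an edge amounts to contracting
or deleting it. The probability of an increasing event can only grow when
edges are added or vertices are identified.

\item[(F4)] The partition function of a ferromagnet can be computed to
relative error $\eps$ \cite{JeSi:ising}, and its spins can be sampled to
within $\eps$ in total variation \cite{RaWi:sample}, in time polynomial
in the size of the input and $1/\eps$. Opening each edge with equal spins
at its ends with probability $p$ then samples the random cluster measure.
\end{itemize}

\begin{dfn}
A \emph{layered ferromagnet} is given by symmetric $N\times N$ matrices
$A,B$ with non-negative entries, $B$ being positive semidefinite. Its
\emph{transfer matrix} is
\[
 K(s,s')=a(s)\,e^{s\cdot Bs'}a(s'),\qquad a(s)=e^{s\cdot As/2},\qquad
 s,s'\in\{\pm1\}^N .
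\]
Let $U=K/\|K\|$ and let $\omega>0$ be the unit vector with
$U\omega=\omega$. The layered ferromagnet has \emph{gap} $\gamma\in(0,1]$
if all other eigenvalues of $U$ are at most $e^{-\gamma}$. It has
\emph{size} $S\ge2$ if $N$, $1/\gamma$ and the entries of $A$ and $B$ are
at most $S$.
\end{dfn}

Here $K$ acts on $\ell^2(\{\pm1\}^N)$. It is positive semidefinite, being
built from the entrywise exponential of a positive semidefinite kernel.
By the Perron--Frobenius theorem $\omega$ is unique, and hence even under
$s\mapsto-s$. Note that $\langle a,K^ka\rangle$ is the partition function
of a ferromagnet on $k+1$ layers, up to an explicit factor coming from
the diagonal of $A$.

We also use an elementary bound. If $X,X'$ are self-adjoint with spectra
in a fixed compact interval and $g$ is $C^2$ on this interval, then
\begin{equation}
 \|g(X)-g(X')\|\le C\|g\|_{C^2}\|X-X'\| .
\label{eq:oplip}
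\end{equation}
Indeed, extend $g$ with compact support, write it as a Fourier integral
and use $\|e^{i\xi X}-e^{i\xi X'}\|\le|\xi|\,\|X-X'\|$.

\section{Mass gap and number of states}
\label{sec:count}

In this section and the next we fix a layered ferromagnet of gap $\gamma$
and size $S$, and a number $\kappa\ge1$. We set
\[
 b=\max\Big(1,\sum_{i,j}B_{ij}\Big),\qquad
 \ell=2+\lceil\gamma^{-1}\log(8b^2)\rceil,\qquad Q=e^{\kappa\gamma\ell}.
\]
Thus $Q\le(8e^3b^2)^\kappa$ is polynomial in $S$. The gap is a statement
about the $\ell^2$ norm. Our first step is to turn it into a pointwise
statement. We write $+$ and $-$ for the two constant configurations.

\begin{prop}
\label{prop:mix}
For all $s,s'$,
\begin{equation}
 \tfrac12\,\omega(s)\omega(s')\le U^\ell(s,s')\le2\,\omega(s)\omega(s').
\label{eq:mix}
\end{equation}
Moreover, $U^\ell(+,+)\le e^{1/4}\,U^\ell(+,-)$.
\end{prop}
\begin{proof}
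We have $K^\ell(s,s')=a(s)a(s')Z(Bs,Bs')$, where $Z(h,h')$ is the
partition function of $\ell-1$ layers with a field $h$ on the first and a
field $h'$ on the last. Now
\[
 \log\frac{Z(h,h')Z(0,0)}{Z(h,0)Z(0,h')}
 =\int_0^1\!\xd t\int_0^1\!\xd t'\sum_{i,j}h_ih'_j\,
 \Cov_{th,t'h'}\big(s^{\text{first}}_i,s^{\text{last}}_j\big).
\]
By (F2) each covariance lies between $0$ and its value at zero field. By
(F1) this value increases when layers are added at both ends. In the
limit it becomes $\langle s_i\omega,U^{\ell-2}s_j\omega\rangle$. Since
$\omega$ is even, $s_j\omega$ is a unit vector orthogonal to $\omega$.
Hence the covariance is at most $e^{-\gamma(\ell-2)}\le1/(8b^2)$. The
fields $Bs$ and $Bs'$ have $\ell^1$ norm at most $b$. It follows that
\[
 U^\ell(s,s')=u(s)u(s')e^{\theta(s,s')},\qquad|\theta|\le\tfrac18,
\]
where $u(s)$ is a constant multiple of $a(s)Z(Bs,0)$. As $u$ is even, the
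second claim follows.

Let $c=\langle u,\omega\rangle$. The equation $\omega=U^\ell\omega$ shows
that $\omega$ and $cu$ agree pointwise up to a factor between $e^{-1/8}$
and $e^{1/8}$. Pairing with $\omega$ shows that $c^2$ lies between the
same bounds. So $U^\ell(s,s')$ and $\omega(s)\omega(s')$ agree up to a
factor between $e^{-1/2}$ and $e^{1/2}$.
\end{proof}

Let $P$ be the spectral projection of $U$ for the interval
$(e^{-\kappa\gamma},1]$. We call its range the \emph{low energy space}.

\begin{cor}
\label{cor:count}
The low energy space has dimension at most $2Q$. Every unit vector $\psi$
in it satisfies $|\psi(s)|\le\sqrt{2Q}\,\omega(s)$.
\end{cor}
\begin{proof}
We have $P\le QU^\ell$ as operators. Therefore
$|\psi(s)|^2\le P(s,s)\le2Q\,\omega(s)^2$. Summing the second inequality
over $s$ bounds $\tr P$.
\end{proof}

\section{Random clusters and low energy states}
\label{sec:clusters}

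The low energy space has polynomial dimension, but it sits inside a space
of dimension $2^N$. We now show how to calculate in it.

\begin{thm}
\label{thm:ising}
Fix $n$ and $\kappa$. Suppose we are given a layered ferromagnet of gap
$\gamma$ and size $S$, functions $F_1,\dots,F_n:\{\pm1\}^N\to[-1,1]$, and
operators $G_1,\dots,G_{n-1}$. Let each $G_j$ be of one of the forms
\begin{itemize}
\item[(a)] $U^l$, with an integer $0\le l\le S$;
\item[(b)] $g(U)$, where $g:[0,1]\to\C$ vanishes on
$[0,e^{-\kappa\gamma}]$ and $\|g\|_{C^2}\le S$.
\end{itemize}
Then $w=\langle\omega,F_1G_1F_2\cdots G_{n-1}F_n\,\omega\rangle$ can be
computed in time $(S/\eps)^C$.
\end{thm}

The proof takes up the rest of this section. Consider the ferromagnet on
the layers $-2\ell,\dots,\ell$. An edge belongs to the \emph{past} if it
has an end in a negative layer. Let $\eta$ be the configuration of the
past edges under the random cluster measure, with law $\PP$. The clusters
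of $\eta$ induce a partition $\pi=\pi(\eta)$ of layer $0$. We call a
cluster of $\eta$ \emph{long} if it meets both layer $0$ and layer
$-\ell$. Choose a site of layer $0$ in each long cluster, and let
$R(\eta)$ be the set of these sites.

Let $\one_\pi(s)$ be the indicator that $s$ is constant on the blocks of
$\pi$, and let $s_I=\prod_{i\in I}s_i$. For each subset
$I\subseteq R(\eta)$ define the vector
\begin{equation}
 e_{\eta,I}=\frac{U^\ell(a\,\one_\pi\,s_I)}{\|U^\ell(a\,\one_\pi)\|} .
\label{eq:vec}
\end{equation}
One configuration gives only a few vectors on average.

\begin{lem}
\label{lem:few}
$\PP(|R(\eta)|\ge j)\le4^{-j}$. In particular, $\EE\,2^{|R(\eta)|}\le2$.
\end{lem}
\begin{proof}
Let the \emph{slab} consist of the edges with an end strictly between the
layers $-\ell$ and $0$. A \emph{crossing} is a cluster of open slab edges
that meets both of these layers. Distinct long clusters contain distinct
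crossings, so it suffices to bound the number of crossings.

Consider the slab alone, with each of the two boundary layers contracted
to a vertex. By (F3) and Proposition~\ref{prop:mix} a crossing exists
with probability
\[
 \frac{U^\ell(+,+)-U^\ell(+,-)}{U^\ell(+,+)+U^\ell(+,-)}
 \le\tanh\tfrac18\le\tfrac18 .
\]
Identifying the two vertices halves the weight of the configurations
without a crossing and leaves the others unchanged. In this \emph{wired}
slab a crossing thus exists with probability at most $1/4$.

Return to the full graph and condition on all edges outside the slab.
Reveal the slab clusters of the sites of layer $0$ one after another,
together with all slab edges that touch them. Stop when $j$ crossings
have been found. No unrevealed edge touches a revealed cluster. The
unrevealed edges therefore carry the random cluster measure of a subgraph
of the slab in which only vertices of the two boundary layers are
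identified. By (F3) the probability of a further crossing is at most that
in the wired slab. The claim follows by induction on $j$.
\end{proof}

The next lemma is the key point. It writes every low energy state exactly
as an average of the vectors (\ref{eq:vec}), with polynomially bounded
coefficients.

\begin{lem}
\label{lem:rep}
Let $\psi$ be a unit vector in the low energy space. There are numbers
$c_I(\eta)$ such that
\[
 \psi=\EE\sum_{I\subseteq R(\eta)}c_I(\eta)\,e_{\eta,I},
\]
and such that for every $\eta$ both $(\sum_I|c_I(\eta)|^2)^{1/2}$ and
$\|\sum_Ic_I(\eta)e_{\eta,I}\|$ are at most $48\,Q^{5/2}$.
\end{lem}
\begin{proof}
Write $\psi=U^{2\ell}\psi'$ with $\psi'$ in the low energy space, so that
$\|\psi'\|\le Q^2$. Put $\tilde\omega=U^\ell a/\langle\omega,a\rangle$. By
(\ref{eq:mix}) we have $\omega/2\le\tilde\omega\le2\omega$.
Corollary~\ref{cor:count} then gives $\psi'=\tilde\omega f$ for a function
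$f$ with $\|f\|_\infty\le3Q^{5/2}$.

Up to a constant, $U^\ell(\tilde\omega f)(s)$ is $a(s)$ times a sum over
the spins of the negative layers. The summand is the weight of the past
edges times the value of $f$ on layer $-\ell$. Expand the past edges as
in (F3). This gives
\begin{equation}
 U^\ell(\tilde\omega f)=\sum_\eta W(\eta)\,a\,\one_{\pi(\eta)}\,f_\eta ,
\label{eq:fk}
\end{equation}
where the weights $W(\eta)\ge0$ do not depend on $f$. The function
$f_\eta$ is the average of $f$ over the signs of those clusters that do
not meet layer $0$. Every site of layer $-\ell$ lies either in such a
cluster or in a long one. Hence $f_\eta$ is a function of the spins in
$R(\eta)$ only, and it is bounded by $\|f\|_\infty$. Expanding it in
characters we get
\[
 f_\eta=\sum_{I\subseteq R(\eta)}\hat f_\eta(I)\,s_I,\qquad
 \sum_I|\hat f_\eta(I)|^2\le\|f\|_\infty^2 .
\]

Now take (\ref{eq:fk}) with $1$ in place of $f$ and pair it with
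$\tilde\omega$. The result is proportional to the partition function of
the layers $-2\ell,\dots,\ell$, decomposed according to $\eta$. So
\[
 W(\eta)\,\langle\tilde\omega,a\one_\pi\rangle=z\,\PP(\eta),\qquad
 z=\langle\tilde\omega,U^\ell\tilde\omega\rangle\le4 .
\]
By (\ref{eq:mix}) we also have
$\|U^\ell(a\one_\pi)\|\le2\langle\omega,a\one_\pi\rangle
\le4\langle\tilde\omega,a\one_\pi\rangle$. Applying $U^\ell$ to
(\ref{eq:fk}) thus yields
\[
 \psi=\EE\left[t(\eta)\,
 \frac{U^\ell(a\one_\pi f_\eta)}{\|U^\ell(a\one_\pi)\|}\right],\qquad
 t(\eta)=\frac{z\,\|U^\ell(a\one_\pi)\|}
 {\langle\tilde\omega,a\one_\pi\rangle}\le16 .
\]
Set $c_I(\eta)=t(\eta)\hat f_\eta(I)$. The first bound is then clear. The
second holds because $U$ has positive entries, so that
$|U^\ell(a\one_\pi f_\eta)|\le\|f\|_\infty U^\ell(a\one_\pi)$ pointwise.
\end{proof}

We replace the expectation by an empirical mean, as in Maurey's well
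known approximation argument. Draw $M$ independent configurations
$\eta_1,\dots,\eta_M$. Let $\Phi$ be the matrix whose columns are all the
vectors $e_{\eta_i,I}$, and let $D$ be the number of columns. Define
\[
 Y=\Phi\,(1+\Phi^*\Phi)^{-1/2},\qquad
 \Pi=YY^*=1-(1+\Phi\Phi^*)^{-1}.
\]
Then $\|Y\|\le1$ and $0\le\Pi\le1$. To an operator $X$ we associate the
$D\times D$ matrix $X^\flat=Y^*XY$.

\begin{lem}
\label{lem:sample}
With probability at least $9/10$ we have $D\le40M$ and
\begin{equation}
 \|(1-\Pi)P\|\le\eps_1,\qquad\text{where}\quad
 \eps_1^2=2\cdot10^5\,Q^6/M .
\label{eq:span}
\end{equation}
\end{lem}
\begin{proof}
For any vector $\psi$, completing the square gives
\[
 \langle\psi,(1-\Pi)\psi\rangle
 =\min_{c\in\C^D}\big(\|\psi-\Phi c\|^2+\|c\|^2\big).
\]
For $\psi$ as in Lemma~\ref{lem:rep} take the vector $c$ with entries
$c_I(\eta_i)/M$. Then $\|c\|^2\le48^2Q^5/M$. Moreover, $\Phi c$ is the
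mean of $M$ independent vectors with expectation $\psi$ and norm at most
$48Q^{5/2}$, so that $\EE\|\psi-\Phi c\|^2\le48^2Q^5/M$. Summing over an
orthonormal basis of the low energy space gives
$\EE\tr P(1-\Pi)P\le4\cdot48^2Q^6/M$. This trace bounds
$\|(1-\Pi)P\|^2$, since $(1-\Pi)^2\le1-\Pi$. By Lemma~\ref{lem:few},
$\EE D\le2M$. Now apply Markov's inequality to both quantities.
\end{proof}

The matrix $U^\flat$ reproduces the low energy part of $U$, and it has no
spurious eigenvalues in that range.

\begin{lem}
\label{lem:calc}
Assume (\ref{eq:span}). If $g$ vanishes on $[0,e^{-\kappa\gamma}]$ then
\[
 \|g(U^\flat)-g(U)^\flat\|\le C\|g\|_{C^2}\,\eps_1 .
\]
Moreover, let $u_j$ and $u_j^\flat$ be the eigenvalues of $U$ and
$U^\flat$ in decreasing order, continued by zeros. Then
$\max(u_j,e^{-\kappa\gamma})$ and $\max(u^\flat_j,e^{-\kappa\gamma})$
differ by at most $3\eps_1$.
\end{lem}
\begin{proof}
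Put $P'=1-P$. By (\ref{eq:span}), $\Pi$ is within $3\eps_1$ of
$P+P'\Pi P'$. So $U^{1/2}\Pi U^{1/2}$ is within $3\eps_1$ of the block
diagonal operator
\[
 U'=UP+U^{1/2}P'\Pi P'U^{1/2}.
\]
The second block has its spectrum in $[0,e^{-\kappa\gamma}]$. Since
$U^\flat$ and $U^{1/2}\Pi U^{1/2}$ have the same non-zero eigenvalues, the
second claim follows from Weyl's inequality.

Write $g(y)=yh(y)$. As $g$ vanishes below $e^{-\kappa}$, we have
$\|h\|_{C^2}\le C\|g\|_{C^2}$. Also $h(U')=h(U)$, because $h$ vanishes on
the second block. Finally,
\[
 g(U^\flat)=Y^*U^{1/2}\,h\big(U^{1/2}\Pi U^{1/2}\big)\,U^{1/2}Y .
\]
The first claim now follows from (\ref{eq:oplip}).
\end{proof}

It remains to calculate the matrices. By a \emph{string} we mean a
product of at most $n$ of the functions $F_j$ and at most $n$ powers of
$U$ of type (a).

\begin{lem}
\label{lem:entries}
For a string $X$, the number $\langle e_{\eta,I},Xe_{\eta',I'}\rangle$ can
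be computed in time $(S/\eps)^C$.
\end{lem}
\begin{proof}
Let $Z_k(\pi,\pi')=\langle a\one_\pi,K^ka\one_{\pi'}\rangle$. This is the
partition function of the ferromagnet on $k+1$ layers in which the blocks
of $\pi$ in the first layer and those of $\pi'$ in the last are
contracted. If $l$ is the total power of $U$ in $X$, the number in
question equals
\[
 \frac{Z_{2\ell+l}(\pi,\pi')}
 {\|K\|^{l}\sqrt{Z_{2\ell}(\pi,\pi)\,Z_{2\ell}(\pi',\pi')}}\;
 \Big\langle s_I^{\text{first}}\,s_{I'}^{\text{last}}\prod F_j\Big\rangle .
\]
The expectation refers to the ferromagnet in the numerator, with each
$F_j$ in $X$ evaluated on the appropriate layer. Its integrand is bounded
by $1$, so it is computed by sampling, using (F4). The prefactor equals
$\langle e_{\eta,\emptyset},U^le_{\eta',\emptyset}\rangle\le1$. It is
therefore enough to know its factors to small relative error, and for the
partition functions this is again (F4).

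To find $\|K\|$, note that
$\langle a,U^\ell a\rangle\le2\langle a,\omega\rangle^2$ by
(\ref{eq:mix}). For $k\ge\ell$ this gives
\[
 \langle a,K^ka\rangle=\|K\|^k\langle a,\omega\rangle^2(1+r_k),\qquad
 0\le r_k\le e^{-\gamma(k-\ell)} .
\]
Thus $\langle a,K^{k+1}a\rangle/\langle a,K^ka\rangle$ approximates
$\|K\|$ to the required relative error for a polynomially bounded $k$. It
is a ratio of partition functions of ferromagnets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Choose a real function $g_0$ that vanishes on $[0,e^{-\gamma}]$, with
$g_0(1)=1$ and $\|g_0\|_{C^2}\le C\gamma^{-2}$. Then
$g_0(U)=\omega\omega^*$. Grouping the factors between the operators of
type (b) into strings $X_i$ we obtain
\[
 w\,\omega\omega^*=g_0(U)X_1\,g_1(U)X_2\cdots X_k\,g_0(U).
\]
Draw $M$ configurations by (F4), each to within $1/(100M)$ in total
variation, and suppose the conclusions of Lemma~\ref{lem:sample} hold.
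Consider the matrix
\[
 \mathcal W=g_0(U^\flat)X_1^\flat\,g_1(U^\flat)X_2^\flat\cdots
 X_k^\flat\,g_0(U^\flat).
\]
By Lemma~\ref{lem:calc} we may replace each $g_i(U^\flat)$ by
$Y^*g_i(U)Y$. Every factor $YY^*=\Pi$ then stands next to some
$g_i(U)=Pg_i(U)P$, and may be dropped by (\ref{eq:span}). Put
$v=Y^*\omega$. Up to errors of norm at most $S^C\eps_1$ we find
\[
 \mathcal W=w\,vv^*,\qquad g_0(U^\flat)=vv^*,\qquad\|v\|=1 .
\]
So if $y$ is a unit eigenvector for the largest eigenvalue of
$g_0(U^\flat)$, then $|\langle y,\mathcal Wy\rangle-w|\le S^C\eps_1$. This
is less than $\eps/2$ for some $M\le(S/\eps)^C$.

All matrices involved have dimension $D\le40M$ and are of the form
\[
 X^\flat=(1+\Phi^*\Phi)^{-1/2}\,(\Phi^*X\Phi)\,(1+\Phi^*\Phi)^{-1/2}
\]
for a string $X$. We compute the entries of $\Phi^*\Phi$ and of the
$\Phi^*X\Phi$ by Lemma~\ref{lem:entries} to accuracy $\eps_2$, with total
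failure probability at most $1/100$, keeping symmetric matrices
symmetric. Their norms are at most $D$. Hence the resulting errors in
$\mathcal W$ and $g_0(U^\flat)$ are at most $(SD)^C\eps_2$, by
(\ref{eq:oplip}) after rescaling. A polynomially small $\eps_2$ therefore
suffices.
\end{proof}

\section{Time-ordered $n$-point functions}
\label{sec:npoint}

We return to the field theory and state our main result.

\begin{thm}
\label{thm:main}
Fix $n$ and $\kappa$. Suppose we are given a lattice $\phi^4$ theory of
gap $m$ and size $L$, and test functions $f_1,\dots,f_n$. Then the
complete and the connected $n$-point functions
\[
 \rho(\phi(f_1)\cdots\phi(f_n))\qquad\text{and}\qquad
 \sigma(\phi(f_1)\cdots\phi(f_n))
\]
can be computed in time $(L/\eps)^C$, where $C$ depends only on $n$ and
$\kappa$.
\end{thm}

The proof has three steps. We replace fields by spins, we truncate the
unbounded operators $\phi_x$, and we deal with the high energies
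introduced by time ordering. The first step is a quantitative form of the
construction in \cite{SiGr:ising} and is proved in the appendix.

\begin{lem}
\label{lem:approx}
Given a lattice $\phi^4$ theory of size $L$ and $\zeta\in(0,1)$, one can
construct in polynomial time a number $\delta$ with
$(\zeta/L)^C\le\delta\le\zeta$, a layered ferromagnet with $N$ and all
entries of $A,B$ at most $(L/\zeta)^C$, and a linear map
$s\mapsto\varphi(s)\in\R^\Lambda$, with the following property. There is
a partial isometry $\iota:\ell^2(\{\pm1\}^N)\to L^2(\R^\Lambda)$ with
$\iota^*\iota\,U=U$ such that the operator
$\hat H=(1-\iota U\iota^*)/\delta$ satisfies
\begin{equation}
 \|(1+\hat H)^{-1}-(1+H)^{-1}\|\le\zeta .
\label{eq:res}
\end{equation}
Moreover, $\|F\iota-\iota\,(F\circ\varphi)\|\le\zeta$ for every
$1$-Lipschitz function $F$ on $\R^\Lambda$. The constants $C$ are
absolute.
\end{lem}

\begin{lem}
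\label{lem:strings}
Let $F_1,\dots,F_n$ be real $1$-Lipschitz functions on $\R^\Lambda$,
bounded by $L$. Let each $G_j$ be either $e^{-\tau H}$ with
$1/L\le\tau\le L$, or $g(H)$, where $g:[0,\infty)\to\C$ vanishes above
$\kappa m$ and $\|g\|_{C^2}\le L$. Then
$\langle\Omega,F_1G_1\cdots G_{n-1}F_n\Omega\rangle$ can be computed in
time $(L/\eps)^C$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:approx} with $\zeta=(\eps/L)^{C}$ for a large $C$.
Each $G_j$, and also the projection onto $\Omega$, is a function of
$(1+H)^{-1}$ with $C^2$ norm at most $L^C$ on $[0,1]$. By (\ref{eq:res})
the operator $\hat H$ has a gap $m/2$ above its ground state
$\iota\omega$. By (\ref{eq:oplip}) we may thus replace $H$ by $\hat H$
and $\Omega$ by $\iota\omega$, with an error $L^C\zeta$. Next,
$\hat H\iota=\iota(1-U)/\delta$. We can therefore move $\iota$ through the
product from right to left. This replaces $\hat H$ by $(1-U)/\delta$ and,
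with a further error $L^C\zeta$, each $F_j$ by $F_j\circ\varphi$.

The layered ferromagnet has gap $\gamma=\delta m/2$. The function
$y\mapsto g((1-y)/\delta)$ vanishes for $y\le1-\delta\kappa m$, and hence
for $y\le e^{-4\kappa\gamma}$. The operator $e^{-\tau(1-U)/\delta}$
differs from $U^l$ by at most $C/l$, where $l=\lceil\tau/\delta\rceil$.
After rescaling the $F_j$ we are in the situation of
Theorem~\ref{thm:ising}, with $4\kappa$ in place of $\kappa$ and
$S\le(L/\eps)^C$.
\end{proof}

\begin{lem}
\label{lem:trunc}
For all real $u_1,\dots,u_{n-1}$ the number
\[
 \langle\Omega,\phi_{x_1}e^{-iu_1H}\phi_{x_2}\cdots
 e^{-iu_{n-1}H}\phi_{x_n}\Omega\rangle
\]
is bounded by $L^C$. For $r\ge1$ it changes by at most $L^C/r$ when every
$\phi_x$ is replaced by $r\sin(\phi_x/r)$.
\end{lem}
\begin{proof}
Give $\phi_x$ weight $1$ and $p_x=-i\partial/\partial\phi_x$ weight $2$.
We claim that a monomial $\mathcal O$ of weight $k$ satisfies
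\begin{equation}
 \|\mathcal O\psi\|\le L^{C_k}\|H_0^k\psi\|
\label{eq:sobolev}
\end{equation}
for Schwartz functions $\psi$. By (\ref{eq:V}), the operators $\phi_x^2$,
$\phi_x^2\phi_y^2$ and $p_x^2$ are bounded by $L^CH_0$ as quadratic forms.
This settles $k\le1$. It also gives
\[
 \|p_x\mathcal O\psi\|^2+\|\phi_x\phi_y\mathcal O\psi\|^2
 \le L^C\|\mathcal O\psi\|\,
 \big(\|\mathcal OH_0\psi\|+\|[H_0,\mathcal O]\psi\|\big).
\]
The commutator is a sum of polynomially many monomials of weight at most
$k+1$, with polynomially bounded coefficients. Every monomial of weight
$k+2$ has the form $p_x\mathcal O$ or $\phi_x\phi_y\mathcal O$, up to
terms of lower weight. So (\ref{eq:sobolev}) follows by induction. Since
the eigenfunctions of $H_0$ are Schwartz functions, it extends to all
vectors in the domains of all powers of $H_0$.

Suppose that a function $\theta$ and all its derivatives are bounded by
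$c(1+|y|^3)$. Expanding $H_0^k\theta(\phi_x)$ and using (\ref{eq:sobolev})
we get
$\|H_0^k\theta(\phi_x)\psi\|\le cL^{C_k}\|H_0^{k'}\psi\|$, with $k'$
depending only on $k$. This applies to $y$ and to $r\sin(y/r)$ with $c=1$,
and to their difference with $c=1/r$. Now replace the fields one at a
time. The unitaries $e^{-iuH}$ commute with $H_0$, and
$\|H_0^k\Omega\|=E_0^k$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Test functions are entire in the time variable. Two integrations by parts
give
\begin{equation}
 |f_j(t+i\tau,x)|\le L^C\,\frac{e^{\kappa m|\tau|}}{1+t^2},
\label{eq:pw}
\end{equation}
and the same bound holds for the derivative. By Lemma~\ref{lem:trunc} the
complete functions are bounded by $L^C$. In view of (\ref{eq:log}) it
then suffices to compute $\rho$.

We replace $\phi_{x_j}$ by $F_j=r\sin(\phi_{x_j}/r)$ with
$r=(L/\eps)^C$. There are polynomially many choices of the sites $x_j$
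and of the ordering of the times, and we treat them separately. For the
ordering $t_1>\dots>t_n$ put $u_j=t_j-t_{j+1}$. Omitting the sites from
the notation, we must compute
\begin{equation}
 \int_\R\xd t_n\int_{[0,\infty)^{n-1}}\xd u\;\prod_{j=1}^nf_j(t_j)\,
 \langle\Omega,F_1e^{-iu_1H}F_2\cdots e^{-iu_{n-1}H}F_n\Omega\rangle .
\label{eq:sector}
\end{equation}
Set $E=n\kappa m$. Let $\chi$ be a smooth function with values in $[0,1]$
that equals $1$ below $E+m$ and $0$ above $E+2m$, with
$\|\chi\|_{C^2}\le L^C$. Insert $1=\chi(H)+(1-\chi(H))$ next to each
exponential and expand.

Wherever the factor $1-\chi(H)$ occurs we rotate the contour to
$u_j=-i\tau_j$ with $\tau_j\ge0$. To justify this, note that in the lower
half plane
\[
 \|e^{-iu_jH}(1-\chi(H))\|\le e^{-(E+m)|\operatorname{Im}u_j|},
\]
whereas by (\ref{eq:pw}) the product of the test functions grows at most
like $e^{E|\operatorname{Im}u_j|}$. So the integrand is bounded throughout
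by
\[
 (L/\eps)^C\prod_{j<n}e^{-m|\operatorname{Im}u_j|}
 \prod_{j\le n}\frac1{1+(\operatorname{Re}t_j)^2},
\]
and there is no contribution from infinity. The same bound allows us,
with negligible error, to restrict the real variables to size at most
$(L/\eps)^C$ and the rotated ones to
\[
 (\eps/L)^C\le\tau_j\le Cm^{-1}\log(L/\eps).
\]

On this domain $e^{E\tau_j}\le(L/\eps)^{Cn\kappa}$, so the test functions
are polynomially bounded. The integrand also has a polynomially bounded
gradient, since $\|H\chi(H)\|\le E+2m$ and $\|He^{-\tau H}\|\le1/\tau$. We
may thus replace the $n$-dimensional integral by a Riemann sum with
polynomially many terms. In each term we write
\[
 e^{-\tau H}(1-\chi(H))=e^{-\tau H}-e^{-\tau H}\chi(H).
\]
Every operator between two of the $F_j$ is now $e^{-\tau H}$,
$e^{-\tau H}\chi(H)$ or $e^{-iuH}\chi(H)$. Lemma~\ref{lem:strings}
applies, with $n\kappa+2$ in place of $\kappa$ and $(L/\eps)^C$ in place
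of $L$. It computes each term to the required polynomial accuracy.
\end{proof}

\section{Extensions and applications}
\label{sec:ext}

\subsection{The spectrum}

A polynomial bound on the number of low lying states is a common
hypothesis in the study of gapped systems \cite{Has:entropy,ALVV:rrg}.
For lattice $\phi^4$ theories it follows from the gap, and the levels can
be found.

\begin{cor}
\label{cor:spec}
In a lattice $\phi^4$ theory of gap $m$ and size $L$, the operator $H$ has
at most $(\kappa L)^{c\kappa}$ eigenvalues in $[0,\kappa m]$, where $c$ is
an absolute constant. Let $h_1\le h_2\le\cdots$ be the eigenvalues of $H$,
counted with multiplicity. For fixed $\kappa$, all the numbers
$\min(h_j,\kappa m)$ can be computed in time $(L/\eps)^C$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:approx} with $\zeta$ a sufficiently high fixed power
of $1/(\kappa L)$. By (\ref{eq:res}) and Weyl's inequality, $\hat H$ has
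gap $m/2$, and it has at least as many eigenvalues below $2\kappa m$ as
$H$ has in $[0,\kappa m]$. These give eigenvalues of $U$ above
$e^{-8\kappa\gamma}$, where $\gamma=\delta m/2$. The first claim now
follows from Corollary~\ref{cor:count}. For the second, take $\zeta$
polynomially small in $\eps$ as well. Then compute $U^\flat$ as in the
proof of Theorem~\ref{thm:ising}, with $\eps_1$ much smaller than
$\delta\eps$, and use the second part of Lemma~\ref{lem:calc}.
\end{proof}

The exponent must grow linearly with $\kappa$. Indeed, identical uncoupled
oscillators with gap exactly $m$ have at least
$\binom{|\Lambda|}{\lfloor\kappa\rfloor}$ such levels.

\subsection{Scattering amplitudes}

The time ordering may be omitted.

\begin{cor}
\label{cor:wightman}
Under the hypotheses of Theorem~\ref{thm:main}, the expectation value
$\langle\Omega,\phi(f_1)\cdots\phi(f_n)\Omega\rangle$ of the ordinary
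operator product can be computed in time $(L/\eps)^C$.
\end{cor}
\begin{proof}
In (\ref{eq:sector}) each $u_j$ now runs over all of $\R$. Shifting the
contour down to infinity shows that the terms with a factor $1-\chi(H)$
vanish. The remaining term is treated as before.
\end{proof}

In Haag--Ruelle theory \cite{Haa:lqp} an S-matrix element is the limit of
such expectation values. The test functions have frequencies near the
mass shell and are localized near times $\pm t_0$, with $t_0\to\infty$.
For given wave packets $n$ and $\kappa$ stay fixed, while $L$ grows
polynomially with $t_0$. So these approximants are computable at a cost
polynomial in $t_0$, the volume, the inverse lattice spacing and $1/\eps$.

It follows that a continuum amplitude is classically computable in time
polynomial in $1/\eps$ whenever its lattice approximants converge at a
polynomial rate in these parameters. We do not prove such a rate here.
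The quantum algorithm of \cite{JLP:science,JLP:qic} needs one as well,
and there the discretization error is estimated by effective field
theory. That algorithm is also polynomial in the energy and in the number
of particles, which ours is not. In view of the BQP-completeness result
of \cite{JKLP:bqp}, one should not expect a classical algorithm with that
property.

\subsection{Quantum Ising models}

Let $X_x,Z_x$ be Pauli matrices and consider
\[
 H_0=-\sum_{x\neq y}J_{xy}Z_xZ_y-\sum_xh_xX_x ,
\]
with $0\le J_{xy}=J_{yx}\le L$, $1/L\le h_x\le L$ and $|\Lambda|\le L$.
Assume a gap $m$ with $m^{\pm1}\le L$.

\begin{cor}
Theorem~\ref{thm:main} and Corollaries~\ref{cor:spec} and
\ref{cor:wightman} hold for this model, with $Z_x$ in place of $\phi_x$.
\end{cor}
\begin{proof}
Let $V=-\sum J_{xy}Z_xZ_y$. The operator
$e^{-\delta V/2}e^{\delta\sum h_xX_x}e^{-\delta V/2}$ is a multiple of the
transfer matrix with $A=\delta J$ and with $B$ diagonal,
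$B_{xx}=-\frac12\log\tanh(\delta h_x)$. Since all operators are bounded,
$\|U-(1-\delta H)\|\le L^C\delta^2$ for small $\delta$. This replaces
Lemma~\ref{lem:approx}, with $\iota$ the identity.
Lemma~\ref{lem:trunc} is not needed, and the rest of the argument is
unchanged.
\end{proof}

\subsection{Algorithmic considerations}

The algorithm has a simple structure. It samples cluster configurations
and stores for each a partition and a short list of sites. It estimates
matrices indexed by these data. It then diagonalizes $U^\flat$. Real time
enters only through the functions that are applied to the eigenvalues. An
error in an energy level produces an error in the phase that grows
linearly with time, which is why the exponential loss of analytic
continuation does not occur.

The use of partitions matters. Sampled spin configurations would also
give a spanning set, by Proposition~\ref{prop:mix}. But their overlaps are
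partition functions with boundary fields of both signs, to which (F4)
does not apply. A partition only contracts vertices, and the signs are
confined to the bounded observables $s_I$.

We have made no attempt to optimize the exponents, and those given by the
proof are too large for practical use.

\section{Conclusions}
\label{sec:concl}

At energies bounded in units of the gap, the real-time $n$-point functions
of lattice $\phi^4$ theory can be computed classically in polynomial time.
Neither strong coupling, nor high precision, nor long times lead to an
exponential cost. Any superpolynomial quantum advantage in computing these
functions must come from letting the number of fields or the ratio of
energy to mass grow.

The result has clear limits. It is useful only in the symmetric phase,
since in the broken phase the finite volume gap is exponentially small.
It concerns the lattice theory, and a statement about the continuum needs
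in addition a rate of convergence. It also depends on ferromagnetism,
through (F1)--(F4). We do not know whether a similar theorem holds for
fields with several components, for gauge fields or for fermions.

\appendix
\section{Appendix}

We prove Lemma~\ref{lem:approx}. All constants here are absolute. We
first discretize time with a step $\delta$ and then replace each field
variable by a sum of $k$ spins.

\emph{Discretization of time.} Put $v=e^{-\delta V/2}$ and
$\Theta=v\,e^{\delta\Delta/2}\,v$. Let $\mathcal D$ be the symmetric kernel
of $\Theta-e^{-\delta H_0}$. With $W$ a Brownian motion in $\R^\Lambda$,
the Feynman--Kac formula gives
\[
 \int|\mathcal D(\phi,\phi')|\,\xd\phi'\le
 \EE\Big|e^{-\delta(V(\phi)+V(\phi+W_\delta))/2}
 -e^{-\int_0^\delta V(\phi+W_t)\xd t}\Big| .
\]
Let $\beta=\|\nabla\log V\|_\infty\max_{t\le\delta}|W_t|$. By (\ref{eq:V}),
$\EE\beta\le L^C\delta^{1/2}$ and $\EE\beta^4\le L^C\delta^2$. If
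$\beta\le1$, both exponents lie between $-\delta V(\phi)e^{\beta}$ and
$-\delta V(\phi)e^{-\beta}$. The two exponentials then differ by at most
$C\beta(1-e^{-\delta V(\phi)})$. The event $\beta>1$ has probability at
most $L^C\delta^2$, while $1-e^{-\delta V}\ge\delta/2$. Hence the integral
is at most $L^C\delta^{1/2}(1-e^{-\delta V(\phi)})$. Using
$2|\psi(\phi)\psi(\phi')|\le|\psi(\phi)|^2+|\psi(\phi')|^2$ and
$\Theta\le e^{-\delta V}$ we obtain
\[
 \pm(\Theta-e^{-\delta H_0})\le L^C\delta^{1/2}\,(1-\Theta).
\]
Inversion reverses operator inequalities, and
$0\le\delta/(1-e^{-\delta y})-1/y\le\delta$ for $y>0$. Since $H_0\ge1$, it
follows for $\delta\le L^{-C}$ that
\begin{equation}
 \|\delta(1-\Theta)^{-1}-H_0^{-1}\|\le L^C\delta^{1/2}.
\label{eq:trotter}
\end{equation}

\emph{Discretization of the field.} Let $k\ge(L/\delta)^C$ be even. Attach
$k$ spins to each site $x$ and let $z_x$ be their sum, so that
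$N=k|\Lambda|$. Set
\[
 \alpha_x=(12\,\delta\lambda_xk^3)^{-1/4},\qquad
 \varphi_x(s)=\alpha_xz_x,\qquad y_x=z_xk^{-3/4}.
\]
Then $\delta\lambda_x\varphi_x^4=y_x^4/12$. Let $V_2$ be the quadratic part
of $V$. We define $A$ and $B$ by the forms
\[
 s\cdot As=\sum_x\frac{z_x^2}{2k}-\frac{|\varphi(s)|^2}{\delta}
 -\delta V_2(\varphi(s)),\qquad
 s\cdot Bs'=\frac{\varphi(s)\cdot\varphi(s')}{\delta}.
\]
The matrix $B$ is positive semidefinite with non-negative entries. The
entries of $A$ are non-negative as well, because $J_{xy}\ge0$ and
$\alpha_x^2(\delta^{-1}+\delta L)\le1/(2k)$ for $k$ as above.

For each value $\varphi$, let $\iota$ send the normalized indicator of the
set $\{s:\varphi(s)=\varphi\}$ to the normalized indicator of the cell
$\prod_x[\varphi_x-\alpha_x,\varphi_x+\alpha_x)$. Let $\iota$ vanish on
the orthogonal complement of these indicators. As $K(s,s')$ depends only
on $\varphi(s)$ and $\varphi(s')$, we have $\iota^*\iota U=U$. The claim
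about Lipschitz functions holds once the cells have diameter at most
$\zeta$.

The kernel of $\iota K\iota^*$ is constant on pairs of cells and zero
elsewhere. Counting the configurations with given $z_x$ shows that a
positive multiple $\hat\Theta$ of $\iota K\iota^*$ has the values
\[
 \hat v(\varphi)\,(2\pi\delta)^{-|\Lambda|/2}
 e^{-|\varphi-\varphi'|^2/2\delta}\,\hat v(\varphi'),\qquad
 \hat v(\varphi)=v(\varphi)\prod_xq(z_x)^{1/2},
\]
where
\[
 q(z)=\binom{k}{(k+z)/2}\binom{k}{k/2}^{-1}
 \exp\Big(\frac{z^2}{2k}+\frac{z^4}{12k^3}\Big).
\]
The entropy bound for binomial coefficients gives $q(z)\le k+1$ for all
$z$. If $|y_x|\le k^{1/24}$, Stirling's formula gives
$q(z_x)=1+O(k^{-1/4})$. If $|y_x|>k^{1/24}$ for some $x$, then by
(\ref{eq:V}) both $v$ and $\hat v$ are at most
$(k+1)^{|\Lambda|}\exp(-k^{1/6}/48)$. The same bound holds for $v$ outside
the union of the cells. For $k\ge(L/\delta)^C$ we thus have
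$|\hat v-v|\le L^Ck^{-1/4}$ at all cell centers. Moreover, $v\le1$ has
Lipschitz constant at most $L^C$. Rounding the arguments of the heat
kernel to cell centers changes it by a kernel whose rows have $L^1$ norm
at most $(L/\delta)^C\max_x\alpha_x$. By the Schur test,
\begin{equation}
 \|\hat\Theta-\Theta\|\le(L/\delta)^Ck^{-1/4}.
\label{eq:grid}
\end{equation}

\emph{Normalization.} Put $\hat H_0=(1-\hat\Theta)/\delta$. Since
$(1-\Theta)/\delta\ge1/2$, the estimates (\ref{eq:trotter}) and
(\ref{eq:grid}) give
\[
 \|\hat H_0^{-1}-H_0^{-1}\|\le\zeta',\qquad
 \zeta'=L^C\delta^{1/2}+(L/\delta)^Ck^{-1/4}.
\]
For $\zeta'\le L^{-C}$ the lowest eigenvalue $\hat E_0$ of $\hat H_0$ is
therefore within $L^C\zeta'$ of $E_0$. Take $\xi=E_0-1$ in the identity
\[
 (\hat H_0-\xi)^{-1}-(H_0-\xi)^{-1}
 =\frac{\hat H_0}{\hat H_0-\xi}\,\big(\hat H_0^{-1}-H_0^{-1}\big)\,
 \frac{H_0}{H_0-\xi}.
\]
The outer factors have norm at most $L^C$. Finally,
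$\hat H=(\hat H_0-\hat E_0)/(1-\delta\hat E_0)$. Hence the left hand side
of (\ref{eq:res}) is at most $L^C\zeta'$. Choosing first $1/\delta$ and
then $k$ as sufficiently high powers of $L/\zeta$ proves the lemma. \qed

\end{document}
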